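# Root-n Inference in Nonlinear Conditional Moment Models with Endogeneity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how much smoothness is needed for root-$n$ inference on an average of a function that solves a nonlinear, ill-posed conditional moment restriction, as in nonparametric quantile instrumental variables. Let the function have smoothness $\beta$ in dimension $d$, and let $a$ be the degree of ill-posedness. The usual $n^{-1/4}$ condition on the first step requires $\beta>a+d/2$. When $a\ge d/4$ and the adjoint solution is only assumed to be square integrable, we show that the exact threshold is $\beta=a+d/4$. Above it, we construct an asymptotically normal estimator with the usual influence function. Below it, no estimator is root-$n$ consistent, even for a linear target with a finite variance bound. We also treat smaller $a$ and smoother adjoint solutions. The residual need not be differentiable.

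## 1 Introduction

Many structural models define an unknown function $\eta_0$ through a restriction $\mathbb E[g(W,\eta_0(X))\mid Z]=0$, in which $X$ is endogenous and $g$ is nonlinear (Ai and Chen, 2003). A leading case is quantile instrumental variables (Chernozhukov, Imbens and Newey, 2007; Horowitz and Lee, 2007). Interest usually centers on an average of $\eta_0$.

First-order theory for such averages leaves a remainder that is quadratic in the error of the first step. The remainder is either assumed to be negligible or controlled by an $n^{-1/4}$ rate (Chen and Pouzo, 2015; Chen, Pouzo and Powell, 2019; Chernozhukov et al., 2022). The best rate for $\eta_0$ is $n^{-\beta/(2\beta+2a+d)}$, even for a linear residual (Chen and Reiss, 2011), so this route requires $\beta>a+d/2$.

Higher-order Neyman orthogonality offers a way around the $n^{-1/4}$ condition. Bonhomme, Jochmans, Newey and Weidner (2026), henceforth BJNW, obtain moments that are orthogonal to any order. They assume a finite-dimensional nuisance parameter, a differentiable moment function and a Jacobian of full rank, and they leave nonparametric nuisance components as an open problem. In the model above the nuisance is a function, the residual may be discontinuous, and the inverse Jacobian is unbounded.

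In this paper we solve that problem for mildly ill-posed models. Let $\gamma\ge0$ be the smoothness of the adjoint solution, the function that multiplies the residual in the influence function. Theorem 1 gives root-$n$ inference when
$$\beta>a+d/4\qquad\text{and}\qquad \beta+\gamma>d/2 .$$
The second inequality follows from the first when $a+\gamma\ge d/4$. Theorem 2 shows that no estimator is root-$n$ consistent when $\beta<a+d/4$ and $\gamma<d/4$. It also shows that root-$n$ estimation fails when $\beta<a/2$, however smooth the adjoint solution is. Both lower bounds hold for a linear target, and both are caused by the curvature of the residual.

Our estimator keeps the central device of BJNW, which is to estimate products of population moments from independent copies of the data. We add three ingredients. Interpolation replaces differentiation of the residual. Products of high-frequency estimation errors are truncated. Finally, the Jacobian is inverted by a randomized iteration whose noise can be controlled one frequency at a time.

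The threshold $d/4$ goes back to Bickel and Ritov (1988). Robins et al. (2008, 2009) and Liu et al. (2017) develop higher-order methods and lower bounds when the nuisance functions are regressions. Recent extensions to nonlinear targets, also without endogeneity, include Zhang, Liu and Zhang (2026) and the preprint arXiv:2612.28523. Bennett et al. (2023) and Liu, Mukherjee and Robins (2023, Appendix C) allow endogeneity but need a linear residual. The closest result is that of Breunig and Chen (2023), who find the threshold $a+d/4$ for a quadratic target with a linear residual. We are not aware of an earlier sharp threshold with a nonlinear residual and endogeneity.

Several tools are borrowed. Our truncation has the form of the paralinearization of Bony (1981), and related truncations appear in Kerkyacharian and Picard (1996) and Robins et al. (2008). Correcting an estimated inverse by a series is due to Robins et al. (2008) and Liu et al. (2017). Newey and Robins (2018) use separate subsamples for separate factors. The lower bounds use the mixture method described in Ingster and Suslina (2003).

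Section 2 states the model and Section 3 explains the threshold. Section 4 constructs the estimator, Section 5 gives the main results, and Section 6 concludes. Proofs are in the Appendix.

## 2 Setup

### 2.1 Model and parameter of interest

We observe i.i.d. draws $W_1,\dots,W_n$ of a vector $W$ that includes $X,Z\in[0,1]^d$. For known scalar functions $g$ and $m$,
$$\mathbb E[g(W,\eta_0(X))\mid Z]=0,\qquad \theta_0=\mathbb E[m(W,\eta_0(X))].\tag{1}$$
Write $\bar g(X,Z,t)=\mathbb E[g(W,t)\mid X,Z]$, and define $\bar m$ in the same way. Fix constants $M\ge1$ and $M_1,M_2,\dots$.

**Assumption 1 (Regularity).** The densities of $X$ and of $Z$ are bounded by $M$. For $t,t'\in[-2,2]$ and $p\ge1$,
$$|g(W,t)|\le M,\qquad \mathbb E[\{g(W,t)-g(W,t')\}^2\mid X,Z]\le M|t-t'|,\qquad |\partial_t^p\bar g(X,Z,t)|\le M_p .$$
The same bounds hold for $m$.

The proofs use only finitely many derivatives. Smoothness is required in $t$, and not in $X$ or $Z$.

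**Example 1 (Quantile instrumental variables).** Let $g(W,t)=\mathbf 1\{Y\le t\}-\tau$ and $m(W,t)=\omega(X)t$ for a bounded weight $\omega$. Assumption 1 asks that $Y$ have a smooth conditional density on $[-2,2]$.

**Example 2 (Multiplicative errors).** Let $Y=e^{\eta_0(X)}U$ be bounded, with $\mathbb E[U\mid Z]=1$. Then $g(W,t)=Ye^{-t}-1$, and $m(W,t)=e^t$ gives the average structural response.

### 2.2 Nuisance functions and the Jacobian inverse

Inner products and norms refer to Lebesgue measure on $[0,1]^d$. For an operator, $\|\cdot\|_p$ is its norm on $L^p$.

Resolutions $J,K,L$ are powers of two. Let $V_1\subset V_2\subset V_4\subset\cdots$ have a union that is dense in $L^2$. We assume that $V_J$ has an orthonormal basis $(\varphi_{Jk})_k$ of at most $C_0J^d$ functions, with
$$\sup_x\sum_k|\varphi_{Jk}(x)|\le C_0J^{d/2},\qquad \max_k\|\varphi_{Jk}\|_1\le C_0J^{-d/2}.$$
Wavelets and piecewise polynomials qualify. The orthogonal projection $\Pi_J$ onto $V_J$ then satisfies $\|\Pi_J\|_\infty\le C_0^2$. Put $\Pi_L=0$ for $L<1$ and $\Delta_L=\Pi_L-\Pi_{L/2}$.

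Define the population moment $F$ and its Jacobian $T$ by
$$\langle u,F(\eta)\rangle=\mathbb E[u(Z)g(W,\eta(X))],\qquad \langle u,Tv\rangle=\mathbb E[u(Z)\,\partial_t\bar g(X,Z,\eta_0(X))\,v(X)].$$

**Assumption 2 (Smoothness).**

(i) $\eta_0$ belongs to $\mathcal H=\{\eta:\|\eta\|_\infty\le1,\ \|\eta-\Pi_J\eta\|_\infty\le MJ^{-\beta}\text{ for all }J\}$.

(ii) There is an $\alpha_0$ with $\|\alpha_0\|_2\le M$ and $\|\alpha_0-\Pi_J\alpha_0\|_2\le MJ^{-\gamma}$ for all $J$, such that
$$\mathbb E[\partial_t\bar m(X,Z,\eta_0(X))\,v(X)]=\langle\alpha_0,Tv\rangle\qquad\text{for all }v\in L^2.\tag{2}$$

For sufficiently regular wavelets, $\mathcal H$ is a Hölder class. At $\gamma=0$, part (ii) is the standard condition for a finite variance bound (Severini and Tripathi, 2012; Ai and Chen, 2012).

**Assumption 3 (Ill-posedness and identification).**

(i) For $L\le J$ and $v\in V_J$, we have $\|\Pi_Lv\|_2\le ML^a\|\Pi_JTv\|_2$ and $\|v\|_\infty\le MJ^a\|\Pi_JTv\|_\infty$.

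(ii) For all $J$, we have $\|T-T\Pi_J\|_\infty\le MJ^{-a}$ and $\|T-\Pi_JT\|_2\le MJ^{-a}$.

(iii) For all $\eta\in\mathcal H$,
$$Q(\eta):=\sup_{J,k}J^{-d/2}|\langle\varphi_{Jk},F(\eta)\rangle|\ \ge\ (\|\eta-\eta_0\|_\infty/4)^M .$$

Parts (i) and (ii) say that $T$ damps resolution $J$ by the factor $J^{-a}$. They are sieve link and stability conditions of the kind used by Blundell, Chen and Kristensen (2007) and Chen and Christensen (2018). They are imposed at $\eta_0$ only, and the higher derivatives of $F$ need not be smoothing. Part (iii) is a global identification condition whose only role is to supply a starting value.

Let $\mathcal P$ be the set of distributions that satisfy (1) and Assumptions 1–3.

## 3 Main ideas

This section is heuristic. Expand (1) around a preliminary estimator $\hat\eta$ and solve for $v=\eta_0-\hat\eta$ in $V_J$. The linear part of the expansion leaves a bias of order $J^{-\beta-\gamma-a}$. The Jacobian can be estimated as long as $J^{2a+d}$ is small relative to $n$. These two requirements are compatible when $\beta+\gamma>d/2$.

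The nonlinear part involves powers of $v$. Multiplying independent estimates of $v$ removes the bias from squaring noise, but it adds variance. At resolution $L$, each coefficient of $v$ is estimated with standard error $L^an^{-1/2}$. A product of components at resolutions $L'\le L$ therefore contributes a variance of order $(LL')^{2a}L'^{\,d}/n^2$. Omitting the product costs a bias of order $(LL')^{-\beta}$.

We keep a product only if $LL'\le K^2$. The added variance is then about $K^{4a+d}/n^2$ and the bias is about $K^{-2\beta}$. Both can be made negligible when $\beta>a+d/4$.

The estimated products are fed back through the inverse Jacobian, which magnifies them by up to $J^a$. The proof shows that this feedback remains stable all the way down to the same threshold.

## 4 Construction of the estimator

A *batch* is a set of $N=\lfloor n/\log^2n\rfloor$ observations. We use $O(\log n)$ disjoint batches. The remaining $n-o(n)$ observations form the *main sample*. The tuning parameters $J_0,J_1,J,K,b,q,R$ are specified in Section 4.4.

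### 4.1 Interpolation in place of derivatives

Given a preliminary estimator $\hat\eta$, let $\sum_{p=0}^qg_p(W)t^p$ be the polynomial that equals $g(W,\hat\eta(X)+t)$ at $t=0,b,\dots,qb$. Define $m_p(W)$ from $m$ in the same way, and set
$$\langle u,\Gamma_pv\rangle=\mathbb E[u(Z)g_p(W)v(X)],\qquad \langle\mu_p,v\rangle=\mathbb E[m_p(W)v(X)].$$

Let $\hat\Gamma_pv$ be the element of $V_J$ whose inner product with each $u\in V_J$ is the batch average of $u(Z)g_p(W)v(X)$. Let $\hat\mu_p(v)$ be the batch average of $m_p(W)v(X)$. Every occurrence of $\hat\Gamma_p$ or $\hat\mu_p$ uses a new batch.

### 4.2 Inverting the Jacobian

Let $A$ be the restriction of $\Pi_J\Gamma_1$ to $V_J$. Let $\Lambda$ be the inverse of one realization of $\hat\Gamma_1$ on $V_J$. For $r\in V_J$, define $\operatorname{solve}(r)=x_R$ by
$$x_0=0,\qquad x_k=x_{k-1}+\Lambda(r-\hat\Gamma_1x_{k-1}),\quad k=1,\dots,R.\tag{3}$$

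### 4.3 Truncated products and the estimator

For $p\ge2$ and $v_1,\dots,v_p\in V_J$, define the function
$$P_p(v_1,\dots,v_p)=\prod_{i=1}^p\Pi_Kv_i+p\sum_{K<L\le J}(\Delta_Lv_p)\prod_{i<p}\Pi_{K^2/L}v_i .\tag{4}$$
Start from $v^{(0)}=0$. Given copies $v_1,\dots,v_q$ of $v^{(k)}$, computed from disjoint batches with the same $\hat\eta$ and $\Lambda$, put
$$v^{(k+1)}=\operatorname{solve}\Big(-\hat\Gamma_01-\sum_{p=2}^q\hat\Gamma_pP_p(v_1,\dots,v_p)\Big).\tag{5}$$
Unrolling (5) gives a sum over rooted trees in which each node has its own data, as in BJNW.

Finally, take copies $v_1,\dots,v_q$ of $v^{(R)}$. Let $\tilde v$ be the result of one more step (5), with $\hat\Gamma_01$ now computed from the main sample. Writing $\mathbb P_n$ for the average over the main sample, the estimator is
$$\hat\theta=\mathbb P_n\,m(W,\hat\eta(X))+\hat\mu_1(\tilde v)+\sum_{p=2}^q\hat\mu_p\big(P_p(v_1,\dots,v_p)\big).\tag{6}$$

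For standard errors, let $\hat\mu\in V_J$ represent $\hat\mu_1$ on $V_J$, and put $\hat\alpha=\Lambda^*\hat\mu$. Let $\hat\sigma^2$ be the main-sample variance of $m(W,\hat\eta(X))-\hat\alpha(Z)g(W,\hat\eta(X))$. If any step is undefined, set $\hat\theta=0$.

### 4.4 Preliminary estimator and tuning

Write $x_n\ll y_n$ if $x_n/y_n=O(n^{-c})$ for some $c>0$. Let
$$J_0\asymp N^{1/(2\beta+2a+d)},\qquad \kappa_0=\frac{\beta}{2d},\qquad \kappa_1=\frac{\min\{1/5,\kappa_0\}}{M},\qquad J_1\asymp\min\{J_0,n^{\kappa_1/\beta}\},$$
with $J_1\le J_0$. The preliminary estimator is computed in two steps.

1. Minimize the batch analogue of $Q$, restricted to resolutions at most $n$, over an $O(n^{-\kappa_0})$-net of $\mathcal H$ in the sup norm. Project the minimizer onto $V_{J_1}$.
2. Suppose the current estimator has resolution $J'<J_0$. Move to the largest resolution not exceeding $\min\{J_0,J'^{\,2\beta/(\beta+a)}\}$. At that resolution, compute $\Lambda$ and then $\lceil16\log n\rceil$ copies of $\operatorname{solve}(-\hat\Gamma_01)$. Add their coefficientwise median to the estimator. Repeat until the resolution is $J_0$.

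Since $\beta>a$, step 2 is repeated a bounded number of times.

For the final stage we need $J\ge\max\{K,J_0\}$ and
$$\begin{gathered}n^{1/2}\ll K^{2\beta}\ll n,\qquad K^{4a+d}\ll n,\qquad n^{1/2}\ll J^{\beta+\gamma+a},\\ J^{\beta+a}\ll K^{2\beta},\qquad J^{2a+d}\ll n,\qquad J^a\ll J_0^\beta .\end{gathered}\tag{7}$$
Suppose that $\beta>a+d/4$ and $\beta+\gamma>d/2$. Then (7) holds, for small $\kappa>0$, with
$$K\asymp n^{(1+2\kappa)/(4\beta)},\qquad J\asymp\max\big\{K,\ J_0,\ n^{(1+\kappa)/(2\beta+2\gamma+2a)}\big\}.$$
The first five conditions follow by comparing exponents. The fourth implies $J\ll n^{(1+2\kappa)/(2\beta+2a)}$. The last therefore holds for small $\kappa$ if $a/(2\beta+2a)<\beta/(2\beta+2a+d)$. This inequality is $\beta^2>a^2+ad/2$, which follows from $\beta>a+d/4$.

Take $b=n^{-\kappa'}$, with $\kappa'>0$ so small that
$$J_1^{-\beta}\ll b,\qquad J^{a+d/2}n^{-1/2}\ll b.\tag{8}$$
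Take $q\ge2$ with $b^q\le1/n$, and let $R$ be a large integer. Neither $q$ nor $R$ depends on $n$.

## 5 Main results

### 5.1 Root-n inference

Define
$$\psi_0(W)=m(W,\eta_0(X))-\theta_0-\alpha_0(Z)g(W,\eta_0(X)),\qquad \sigma^2=\mathbb E[\psi_0(W)^2].$$

**Theorem 1.** *Let $a,\gamma\ge0$, $\beta>a+d/4$ and $\beta+\gamma>d/2$. If $R$ is large enough, then:*

*(i) $\sqrt n(\hat\theta-\theta_0)$ is bounded in probability, uniformly over $\mathcal P$.*

*(ii) For each distribution in $\mathcal P$, and uniformly over $\mathcal P$ if $\gamma>0$,*
$$\hat\theta-\theta_0=\frac1n\sum_{i=1}^n\psi_0(W_i)+o_P(n^{-1/2}).$$

*(iii) For each distribution in $\mathcal P$, $\hat\sigma^2\to_P\sigma^2$. If $\sigma>0$, then $\sqrt n(\hat\theta-\theta_0)/\hat\sigma\to_d\mathcal N(0,1)$.*

The estimator is thus first-order equivalent to the infeasible estimator that knows both $\eta_0$ and $\alpha_0$.

### 5.2 Lower bounds

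For the converse we use a median restriction and a linear target,
$$g(W,t)=D\big(\mathbf 1\{Y\le t\}-\tfrac12\big),\qquad m(W,t)=Dt,\tag{9}$$
where $D\in\{-1,1\}$ is observed. With $D\equiv1$ this is Example 1 with $\theta_0=\mathbb E[\eta_0(X)]$.

**Theorem 2.** *Let $\beta>0$ and $a,\gamma\ge0$. Let $r_n$ be either of the sequences*

*(i) $r_n=n^{-4\beta_*/(4\beta_*+4a+d)}$, where $\beta_*\ge\max\{\beta,a+\gamma\}$ and $\beta_*>a$;*

*(ii) $r_n=n^{-3\beta/(2\beta+2a)}$.*

*Consider model (9), with a sieve of periodized Daubechies wavelets of sufficiently high order. If $M$ and the $M_p$ are large enough, there is a $c>0$ such that*
$$\liminf_{n\to\infty}\ \inf_{\tilde\theta}\ \sup_{P\in\mathcal P}\ P\big(|\tilde\theta-\theta_0|\ge c\,r_n\big)\ge\tfrac14 ,$$
*where the infimum is over all estimators. If $a>d$ or $a=0$, the bound holds in the submodel with $D\equiv1$.*

The rate in (i) is slower than $n^{-1/2}$ when $\beta_*<a+d/4$. The rate in (ii) is slower than $n^{-1/2}$ when $\beta<a/2$.

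**Corollary 1 (Sharp threshold).** *In the setting of Theorem 2, suppose that $\gamma<d/4$ and $a+\gamma\ge d/4$, or that $\gamma=\beta-a\ge0$. Then $\theta_0$ can be estimated at rate $n^{-1/2}$ uniformly over $\mathcal P$ if $\beta>a+d/4$, and it cannot if $\beta<a+d/4$.*

The first case covers every $a\ge d/4$ when nothing is assumed about the smoothness of $\alpha_0$. The second case is natural because the coefficient in (2) depends on $\eta_0$. The adjoint solution then inherits the smoothness of $\eta_0$, less the $a$ derivatives lost in inverting $T^*$. This is what happens in the proof of Theorem 2(i).

## 6 Conclusion

Independent copies of the data give root-$n$ inference in nonlinear, ill-posed models down to $\beta=a+d/4$. Under the conditions of Corollary 1, no method can do better.

Some cases remain open. For $\gamma\ge d/4$, our results place the threshold between $a/2$ and $a+d/4$. We have not treated the boundary $\beta=a+d/4$. When $a+\gamma<d/4$, we have not shown that $\beta+\gamma>d/2$ is necessary, although Robins et al. (2009) prove this in models without endogeneity. The tuning uses the parameters of the class, and the number of batches is large near the threshold. Adaptive and more economical versions would be needed for empirical work.

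## Appendix: Proofs

### A.1 Notation and preliminary bounds

The constants in $\lesssim$, $\ll$ and $O(\cdot)$ are uniform over $\mathcal P$, and $n$ is large. Constants may depend on $R$, but the exponents implicit in $\ll$ do not. Expectations are conditional on $\hat\eta$ and, except in Lemma 1(iii), on $\Lambda$. Write $f=\Pi_J\Gamma_01$. For random functions define
$$\|y\|_w^2=\sup_{\|u\|_2\le1}\mathbb E\langle u,y\rangle^2,\qquad \|v\|_*^2=\operatorname*{ess\,sup}_x\mathbb E[v(x)^2].$$

By Taylor's theorem, (2) and $F(\eta_0)=0$, every $\eta$ with $\|\eta\|_\infty\le2$ satisfies
$$\|F(\eta)-T(\eta-\eta_0)\|_\infty+\big|\mathbb E\,m(W,\eta(X))-\theta_0-\langle\alpha_0,T(\eta-\eta_0)\rangle\big|\lesssim\|\eta-\eta_0\|_\infty^2.\tag{10}$$
Since $\beta>a$ in the upper bound, (10) and Assumption 3(ii) give
$$\|F(\Pi_J\eta_0)\|_\infty\lesssim J^{-\beta-a}.\tag{11}$$

Call $(\hat\eta,J,\varepsilon)$ *admissible* if $\hat\eta\in V_J$, $\|\hat\eta-\eta_0\|_\infty\lesssim\varepsilon$, and
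$$n^{-1}\le\varepsilon\ll\min\{b,J^{-a}\},\qquad J^{a+d/2}n^{-1/2}\ll b .$$

**Lemma 1.** *For an admissible triple the following hold.*

*(i) The quantities $\|\Gamma_p\|_2$, $\|\Gamma_p\|_\infty$ and $\|\mu_p\|_\infty$ are $O(1)$. The quantities $\|\Gamma_1-T\|_2$, $\|\Gamma_1-T\|_\infty$ and $\|\mu_1-T^*\alpha_0\|_2$ are $O(\varepsilon)$. If $\|v\|_\infty\le b$, then*
$$\Big\|\sum_{p=0}^q\Gamma_pv^p-F(\hat\eta+v)\Big\|_\infty+\Big|\sum_{p=0}^q\langle\mu_p,v^p\rangle-\mathbb E\,m(W,\hat\eta(X)+v(X))\Big|\lesssim n^{-1}.$$

*(ii) $\|A^{-1}\|_\infty\lesssim J^a$, and $\|\Pi_LA^{-1}\|_2\lesssim L^a$ for $L\le J$.*

*(iii) With probability at least $1-1/n$, $\|\mathrm{Id}-A\Lambda\|_2\ll1$.*

*(iv) If $v$ is independent of the batch, then $\|\hat\Gamma_pv-\Pi_J\Gamma_pv\|_w\lesssim b^{-p}N^{-1/2}\|v\|_*$. The root mean square of $\hat\mu_p(v)-\langle\mu_p,v\rangle$ obeys the same bound.*

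*Proof.* (i) The coefficient $g_p$ is $b^{-p}$ times a fixed linear combination of the $q+1$ values of $g$ at the nodes. Hence $|g_p|\lesssim b^{-p}$.

Interpolation commutes with conditional expectation and reproduces polynomials of degree $q$. The Taylor remainder of $\bar g$ is $O(b^{q+1})$ at the nodes. Therefore
$$\mathbb E[g_p\mid X,Z]=\partial_t^p\bar g(X,Z,\hat\eta(X))/p!+O(b^{q+1-p}),$$
and the same holds for $m_p$. An operator of the form $\langle u,Cv\rangle=\mathbb E[u(Z)c(X,Z)v(X)]$ has norm at most $M\|c\|_\infty$ on both $L^2$ and $L^\infty$. The claims follow from $b^q\le1/n$.

(ii) For $v\in V_J$, in either norm, part (i) and Assumption 3(i) give
$$\|\Pi_JTv\|\le\|Av\|+C\varepsilon\|v\|\le\|Av\|+C\varepsilon J^a\|\Pi_JTv\|.$$
Thus $\|\Pi_JTv\|\le2\|Av\|$. Now apply Assumption 3(i) again.

(iii) We use the matrix Bernstein inequality (Tropp, 2012). Consider $N$ i.i.d. centered $k\times k$ matrices $\Xi_i$ with $\|\Xi_i\|\le B$ and $\|\mathbb E\,\Xi_i\Xi_i'\|,\|\mathbb E\,\Xi_i'\Xi_i\|\le s^2$. With probability at least $1-1/n$, their average has norm $O\big(s\sqrt{\log(kn)/N}+B\log(kn)/N\big)$.

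The matrix of $\hat\Gamma_1$ averages $g_1(W)\varphi_J(Z)\varphi_J(X)'$, for which $B\lesssim J^d/b$ and $s^2\lesssim J^d/b^2$. Its error $E$ therefore satisfies $\|E\|_2\ll J^{-a}$. The claim follows from $A\Lambda=(\mathrm{Id}+EA^{-1})^{-1}$.

(iv) For a unit vector $u\in V_J$, we have $\mathbb E[u(Z)^2g_p(W)^2v(X)^2]\lesssim b^{-2p}\|v\|_*^2$. The argument for $\hat\mu_p$ is the same. ∎

From now on we work on the event in (iii). Evaluation at a point is a functional of norm $O(L^{d/2})$ on $V_L$. Part (ii) therefore gives, for random $y\in V_J$, fixed $w\in L^2$ and $L\le J$,
$$\mathbb E\langle w,\Pi_LA^{-1}y\rangle^2\lesssim L^{2a}\|w\|_2^2\|y\|_w^2,\qquad \|\Pi_LA^{-1}y\|_*\lesssim L^{a+d/2}\|y\|_w.\tag{12}$$

### A.2 The linear solver

**Lemma 2.** *Take an admissible triple and a large $R$. Let $r\in V_J$ be independent of the batches in (3), with $\|A^{-1}r\|_*\ll b$. Then $A\operatorname{solve}(r)=r+y$, where $\|y\|_w\ll n^{-1/2}$ and $\|\mathbb Ey\|_\infty\lesssim n^{-2}$.*

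*Proof.* Put $y_k=Ax_k-r$. Then $y_0=-r$ and
$$y_k=(\mathrm{Id}-A\Lambda)y_{k-1}-A\Lambda(\hat\Gamma_1-A)x_{k-1}.$$
Since $x_{k-1}=A^{-1}r+A^{-1}y_{k-1}$, Lemma 1(iv) and (12) give
$$\|y_k\|_w\le\Big(\|\mathrm{Id}-A\Lambda\|_2+\frac{CJ^{a+d/2}}{b\sqrt N}\Big)\|y_{k-1}\|_w+\frac{C\|A^{-1}r\|_*}{b\sqrt N}.$$
The factor in parentheses is $\ll1$, the last term is $\ll n^{-1/2}$, and $\|y_0\|_w\lesssim1$. This proves the first claim for large $R$.

Next, $\mathbb Ey_R=(\mathrm{Id}-A\Lambda)^R\,\mathbb Ey_0$ has $L^2$ norm $O(n^{-3})$ for large $R$. On $V_J$ the sup norm is at most $CJ^{d/2}\le n$ times the $L^2$ norm, which proves the second claim. ∎

### A.3 The preliminary estimator

**Lemma 3.** *With probability tending to one, uniformly over $\mathcal P$, the estimator of Section 4.4 lies in $V_{J_0}$ and satisfies $\|\hat\eta-\eta_0\|_\infty\lesssim J_0^{-\beta}$.*

*Proof. Step 1.* Project $\mathcal H$ onto $V_L$ with $L^d\asymp\sqrt n$, round the coefficients, and pick one element of $\mathcal H$ from each nonempty cell. This gives an $O(n^{-\kappa_0})$-net whose cardinality has logarithm $O(\sqrt n\log n)$.

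The test functions in $Q$ are uniformly bounded, and resolutions above $n$ contribute $O(1/n)$. By Hoeffding's inequality and a union bound, the batch criterion is within $O(n^{-1/5})$ of $Q$ on the whole net, with probability tending to one.

Since $Q(\eta)\lesssim\|\eta-\eta_0\|_\infty$, the minimizer has $Q\lesssim n^{-1/5}+n^{-\kappa_0}$. By Assumption 3(iii) its error is $O(n^{-\kappa_1})$. After projection the error is $O(J_1^{-\beta})$.

*Step 2.* Suppose that $\hat\eta\in V_{J'}$ has error $O(\varepsilon)$, where $\varepsilon=J'^{-\beta}$. In this step, let $J$ denote the next resolution. Then $\varepsilon^2\le J^{-\beta-a}$ and $\varepsilon\ll J^{-a}$. Together with (8), this makes the triple admissible.

Let $v_*=\Pi_J\eta_0-\hat\eta$. By Lemma 1(i) and (11),
$$\|f+Av_*\|_\infty\lesssim J^{-\beta-a}+\varepsilon^2+n^{-1}\lesssim J^{-\beta-a}.$$
Hence $\|A^{-1}f+v_*\|_\infty\lesssim J^{-\beta}$.

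The input $r=-\hat\Gamma_01$ has $\|r+f\|_w\lesssim N^{-1/2}$. By (12), $\|A^{-1}r\|_*\lesssim\varepsilon+J^{a+d/2}N^{-1/2}\ll b$. Lemma 2 and (12) then show that each coefficient of $\operatorname{solve}(r)+A^{-1}f$ has second moment $O(J^{2a}/N)$.

By the inequalities of Chebyshev and Hoeffding, each median is within $CJ^aN^{-1/2}$ of the corresponding coefficient of $-A^{-1}f$, with probability at least $1-n^{-2}$. There are $O(n)$ coefficients. The resulting error in the sup norm is $O(J^{a+d/2}N^{-1/2})$, which is $O(J^{-\beta})$ because $J\le J_0$. The updated estimator thus has error $O(J^{-\beta})$. Induction over the bounded number of repetitions completes the proof. ∎

### A.4 Bias and variance of the truncated products

We now fix $\hat\eta$ as in Lemma 3 and put $\varepsilon=J_0^{-\beta}$. The resolutions $J$ and $K$ satisfy (7), so the triple is admissible. Write $v_*=\Pi_J\eta_0-\hat\eta$ and $P_p(v)=P_p(v,\dots,v)$, and define
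$$\Phi(v)=\Pi_J\sum_{p=2}^q\Gamma_pP_p(v),\qquad \Theta(v)=\langle\mu_0,1\rangle+\langle\mu_1,v\rangle+\sum_{p=2}^q\langle\mu_p,P_p(v)\rangle .$$

**Lemma 4.** *(i) If $v,v'\in V_J$ have sup norms $O(\varepsilon)$, then $\|\Phi(v)-\Phi(v')\|_\infty\lesssim\varepsilon\log n\,\|v-v'\|_\infty$.*

*(ii) If $v\in V_J$ and $\|v-v_*\|_\infty\lesssim J^{-\beta}$, then*
$$\|f+Av+\Phi(v)-\Pi_JF(\hat\eta+v)\|_\infty+\big|\Theta(v)-\mathbb E\,m(W,\hat\eta(X)+v(X))\big|\lesssim K^{-2\beta}\log n .$$

*Proof.* Part (i) holds because (4) has $O(\log n)$ terms, each of which is multilinear of degree at least two.

For (ii), note first that $\|v\|_\infty\lesssim\varepsilon$. We claim that $\|v-\Pi_Lv\|_\infty\lesssim L^{-\beta}$ for all $L$. For $L<J_0$ this follows from $\varepsilon\le L^{-\beta}$. For $J_0\le L<J$ it follows from $v_*-\Pi_Lv_*=\Pi_J\eta_0-\Pi_L\eta_0$. For $L\ge J$ the left side is zero.

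Expanding around $\Pi_Kv$ now gives
$$v^p=(\Pi_Kv)^p+p\,(\Pi_Kv)^{p-1}\sum_{K<L\le J}\Delta_Lv+O(K^{-2\beta}).$$
Replacing $\Pi_Kv$ by $\Pi_{K^2/L}v$ in the $L$th summand changes it by $O\big((K^2/L)^{-\beta}L^{-\beta}\big)=O(K^{-2\beta})$. Hence $\|v^p-P_p(v)\|_\infty\lesssim K^{-2\beta}\log n$, and Lemma 1(i) finishes the proof. ∎

**Lemma 5.** *Let $v_1,\dots,v_q$ be i.i.d. elements of $V_J$ with mean $\bar v$, and suppose that*
$$\|\bar v\|_\infty\lesssim\varepsilon,\qquad \|A(v_1-\bar v)\|_w\lesssim N^{-1/2}.\tag{13}$$
*For $2\le p\le q$, the difference $\hat\Gamma_pP_p(v_1,\dots,v_p)-\Pi_J\Gamma_pP_p(\bar v)$ has mean zero, and its norm $\|\cdot\|_w$ is $\ll n^{-1/2}$. Likewise, $\hat\mu_p(P_p(v_1,\dots,v_p))-\langle\mu_p,P_p(\bar v)\rangle$ has root mean square $\ll n^{-1/2}$.*

*Proof.* The mean is zero by independence and multilinearity. Since (4) has $O(\log n)$ terms, it suffices to bound one of them.

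Each nonzero term is a constant times a product $U_1\cdots U_p$ of independent functions. The factor $U_p$ has resolution $L_p=L$ and the others have resolution $L_i=L'$, where $L'\le K\le L\le J$ and $LL'=K^2$. By (8), (12) and (13),
$$\|\mathbb EU_i\|_\infty\lesssim\varepsilon,\qquad \operatorname{Var}\langle w,U_i\rangle\lesssim\frac{L_i^{2a}\|w\|_2^2}{N},\qquad \|U_i\|_*^2\lesssim\varepsilon^2+\frac{L_i^{2a+d}}{N}\ll b^2 .$$
Independence gives $\|U_1\cdots U_p\|_*\ll b^p$. By Lemma 1(iv), the noise from the new batch is therefore $\ll n^{-1/2}$.

It remains to bound the variance of $\langle w,U_1\cdots U_p\rangle$. Here $w=\mu_p$, or $w=\Gamma_p^*u$ for a unit vector $u\in V_J$, so that $\|w\|_2\lesssim1$. Write
$$\prod_iU_i-\prod_i\mathbb EU_i=\sum_{i=1}^p(U_i-\mathbb EU_i)\prod_{j<i}U_j\prod_{j>i}\math EU_j .$$

For $i=p$, condition on the other factors. The second moment of this term, paired with $w$, is at most a constant times
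$$\frac{L^{2a}}{N}\Big(\varepsilon^2+\frac{L'^{\,2a+d}}{N}\Big)\le\frac1N\Big(J^{2a}\varepsilon^2+\frac{K^{4a+d}}{N}\Big)\ll\frac1n ,$$
by (7). For $i<p$, the term contains the factor $\mathbb EU_p$. Conditioning on the factors $j<i$ then bounds its second moment by $CJ^{2a}\varepsilon^2/N\ll1/n$. ∎

### A.5 Proof of Theorem 1

*Step 1: the recursion.* Let $\bar v_k=\mathbb Ev^{(k)}$ and $\lambda=J^a\varepsilon\log n$, so that $\lambda\ll1$. By Lemma 4(ii), (11) and (7),
$$\|f+Av_*+\Phi(v_*)\|_\infty\lesssim J^{-\beta-a}.$$

We show by induction that $v^{(k)}$ satisfies (13) for $k\le R+1$. This is trivial for $k=0$. Suppose it holds for $k$, and let $r$ be the argument of $\operatorname{solve}$ in (5). Lemmas 1(iv) and 5 give
$$\mathbb Er=-f-\Phi(\bar v_k),\qquad \|r-\mathbb Er\|_w\lesssim N^{-1/2}.$$
Lemmas 1(ii) and 4(i) give
$$\|A^{-1}\mathbb Er-v_*\|_\infty\lesssim J^{-\beta}+\lambda\|\bar v_k-v_*\|_\infty\lesssim\varepsilon.\tag{14}$$
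By (12), $\|A^{-1}r\|_*\ll b$, so Lemma 2 applies. It yields (13) for $k+1$, together with
$$\|A\bar v_{k+1}+f+\Phi(\bar v_k)\|_\infty\lesssim n^{-2}.\tag{15}$$

From (14), (15) and $J^a\le\sqrt n$ we obtain
$$\|\bar v_{k+1}-v_*\|_\infty\lesssim J^{-\beta}+\lambda\|\bar v_k-v_*\|_\infty,\qquad \|\bar v_{k+1}-\bar v_k\|_\infty\lesssim n^{-3/2}+\lambda\|\bar v_k-\bar v_{k-1}\|_\infty .$$
For large $R$, the function $\bar v=\bar v_R$ therefore satisfies
$$\|\bar v-v_*\|_\infty\lesssim J^{-\beta},\qquad \|f+A\bar v+\Phi(\bar v)\|_\infty\lesssim n^{-3/2}.\tag{16}$$

*Step 2: bias.* Let $\bar\eta=\hat\eta+\bar v$. By (16) and Lemma 4(ii),
$$\|\bar\eta-\eta_0\|_\infty\lesssim J^{-\beta},\qquad \|\Pi_JF(\bar\eta)\|_\infty\lesssim K^{-2\beta}\log n .$$
Apply Lemma 4(ii) and both parts of (10), and use $J\ge K$. This gives
$$\Theta(\bar v)-\theta_0=\langle\Pi_J\alpha_0,F(\bar\eta)\rangle+\langle\alpha_0-\Pi_J\alpha_0,(T-\Pi_JT)(\bar\eta-\eta_0)\rangle+O(K^{-2\beta}\log n).$$
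The first term is $O(K^{-2\beta}\log n)$. The second is $O(J^{-\gamma-a-\beta})$ by Assumptions 2(ii) and 3(ii). By (7), $|\Theta(\bar v)-\theta_0|\ll n^{-1/2}$.

*Step 3: the influence function.* Define $\alpha_A=(A^*)^{-1}\Pi_J\mu_1$. By Lemma 1(i), in $L^2$,
$$A^*(\alpha_A-\Pi_J\alpha_0)=\Pi_JT^*(\alpha_0-\Pi_J\alpha_0)+O(\varepsilon).$$
Lemma 1(ii) and Assumption 3(ii) then give
$$\|\alpha_A-\alpha_0\|_2\lesssim J^a\varepsilon+\|\alpha_0-\Pi_J\alpha_0\|_2.\tag{17}$$
In particular, $\|\alpha_A\|_2\lesssim1$.

Let $\tilde f$ be the main-sample version of $\hat\Gamma_01$. The argument of Step 1 applies equally to $\tilde v$. Combined with (16), it shows that
$$A(\tilde v-\bar v)=-(\tilde f-f)+y,\qquad \|y\|_w\ll n^{-1/2},\qquad \|\tilde v\|_*\ll b .$$
By Lemma 1(iv), $\hat\mu_1(\tilde v)$ thus equals $\langle\mu_1,\bar v\rangle-\langle\alpha_A,\tilde f-f\rangle$, up to an error with root mean square $\ll n^{-1/2}$. Lemma 5 handles the remaining terms of (6). Since $g_0=g(W,\hat\eta(X))$ and $m_0=m(W,\hat\eta(X))$, Step 2 gives
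$$\hat\theta-\theta_0=(\mathbb P_n-\mathbb E)\big[m(W,\hat\eta(X))-\alpha_A(Z)g(W,\hat\eta(X))\big]+\rho_n,\qquad \mathbb E\rho_n^2\ll n^{-1}.$$
The function in brackets has bounded variance, and the conditioning events have probability tending to one uniformly. This proves (i).

By Assumption 1 and (17), the function in brackets differs from $\psi_0+\theta_0$ by
$$O\big(\varepsilon^{1/2}+J^a\varepsilon+\|\alpha_0-\Pi_J\alpha_0\|_2\big)$$
in $L^2(P)$. This tends to zero for each $P$, and uniformly if $\gamma>0$. The main sample omits only $o(n)$ observations, so (ii) follows.

*Step 4: the variance.* We have
$$\hat\alpha-\alpha_A=\Lambda^*(\hat\mu-\Pi_J\mu_1)+(A\Lambda-\mathrm{Id})^*\alpha_A .$$
Here $\|\Lambda\|_2\lesssim J^a$ and $\mathbb E\|\hat\mu-\Pi_J\mu_1\|_2^2\lesssim J^d/(b^2N)$. By (8) and Lemma 1(iii), $\|\hat\alpha-\alpha_A\|_2\to_P0$.

The estimated score therefore converges to $\psi_0+\theta_0$ in $L^2(P)$, and it is independent of the main sample. Markov's inequality, the law of large numbers and the central limit theorem give (iii). ∎

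### A.6 Proof of Theorem 2

We use three standard facts about functions on the torus.

- For wavelets of high enough order, the Besov norm $\|v\|_{B^s_{p,r}}$ is equivalent to the $\ell^r$ norm of the sequence $(L^s\|\Delta_Lv\|_p)_L$ (Meyer, 1992).
- For $s>0$, the space $C^s=B^s_{\infty,\infty}$ satisfies $\|uv\|_{C^s}\lesssim\|u\|_\infty\|v\|_{C^s}+\|v\|_\infty\|u\|_{C^s}$.
- For $s'>|s|$ and $1\le p,r\le\infty$, multiplication by $u$ has norm $O(\|u\|_{C^{s'}})$ on $B^s_{p,r}$ (Triebel, 1983, Section 2.8.2).

For periodized wavelets, $V_1$ consists of the constants. In this proof, implicit constants do not depend on $M$.

*Step 1: the design.* For $a>0$, let
$$k(x,z)=1+c_1\sum_{L\ge2}L^{-a}\Delta_L(x,z),$$
where $\Delta_L(x,z)$ is the kernel of $\Delta_L$ and $c_1>0$. We have $\int k(x,z)\,dx=1$ and $\sup_z\int|k(x,z)|\,dx<\infty$.

Give $(X,Z)$ the density $c_0|k|$, where $c_0$ normalizes, and put $D=\operatorname{sign}k(X,Z)$. Both marginal densities are bounded above and away from zero. If $a>d$ and $c_1$ is small, then $k>0$ and $D\equiv1$. In all cases,
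$$\mathbb E[D\,u(Z)v(X)]=\langle u,T_0v\rangle,\qquad T_0=c_0\Big(\Pi_1+c_1\sum_{L\ge2}L^{-a}\Delta_L\Big).$$
For $a=0$, take $X=Z$ uniform, $D\equiv1$, $T_0=\mathrm{Id}$ and $c_0=c_1=1$.

*Step 2: the outcome.* Let $Y=h_X(U)$ with $U\in[-\frac12,\frac12]$. The function $h_x$, chosen below, is an increasing polynomial of degree at most three with bounded coefficients. It satisfies $h_x(0)=0$, and $h_x'\ge8$ on $[-\frac14,\frac14]$. Its inverse $G_x$ therefore maps $[-2,2]$ into $[-\frac14,\frac14]$, with derivatives that are bounded uniformly in $x$.

For $\delta$ in the range of $\Delta_J$ with $\|\delta\|_\infty$ small, let $r_\delta=T_0\delta/f_Z$, where $f_Z$ is the density of $Z$. Under $P_\delta$, the conditional density of $U$ given $(X,Z)$ is
$$1+4D\,r_\delta(Z)\,\ell(u),\qquad \ell(u)=\operatorname{sign}(u)\mathbf 1\{|u|>\tfrac14\}.$$
For $|t|\le2$ we get $\bar g(X,Z,t)=DG_X(t)-r_\delta(Z)$. Assumption 1 thus holds, and $F(\eta)=T_0\{G(\eta)-\delta\}$. Suppressing the argument $x$,
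$$\eta_0=h(\delta),\qquad \theta_0=c_0\int h(\delta),\qquad Tv=T_0\{v/h'(\delta)\},\qquad T_0\alpha_0=c_0h'(\delta).\tag{18}$$
The last equation is (2).

The likelihood ratios $\mathcal L_\delta=dP_\delta/dP_0$ of $(X,Z,U)$ satisfy
$$\mathbb E_{P_0}[\mathcal L_\delta\mathcal L_{\delta'}]=1+8\int (T_0\delta)(T_0\delta')/f_Z .\tag{19}$$

Let $(\chi_k)$ be the wavelets that span the range of $\Delta_J$. For signs $\sigma_k$, put $\delta_{\sigma,s}=J^{-s-d/2}\sum_k\sigma_k\chi_k$. Then
$$\|\delta_{\sigma,s}\|_\infty\lesssim J^{-s},\qquad \|\delta_{\sigma,s}\|_{C^s}\lesssim1,$$
and $\int\delta_{\sigma,s}^2\asymp J^{-2s}$ does not depend on $\sigma$.

*Step 3: the family for (i).* Take $h(u)=16u(1+u)$, and let $\delta$ be $0$ or $\delta_{\sigma,\beta_*}$. By (18),
$$\eta_0=16\delta(1+\delta),\qquad \alpha_0=16+32c_1^{-1}J^a\delta,\qquad \theta_0=16c_0\int\delta^2 .$$
Assumption 2 holds because $\beta_*\ge\beta$ and $\beta_*-a\ge\gamma$.

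Moreover, $16T=T_0(\mathrm{Id}+B)$, where $B$ is multiplication by $-2\delta/(1+2\delta)$. For noninteger $s'\in(a,\beta_*)$, this function tends to zero in $C^{s'}$ as $J\to\infty$. Hence $B$ has norm $o(1)$ on $L^2$, $L^\infty$, $B^{-a}_{2,2}$ and $B^{-a}_{\infty,1}$.

Since $T_0$ commutes with the projections, every $v\in V_{L}$ and $L'\le L$ satisfy
$$\|\Pi_LTv\|_2\asymp\|v+\Pi_LBv\|_{B^{-a}_{2,2}}\gtrsim L'^{-a}\|\Pi_{L'}v\|_2,\qquad \|v\|_\infty\le2\|v+\Pi_LBv\|_\infty\lesssim L^a\|\Pi_LTv\|_\infty .$$
This is Assumption 3(i). For $a>0$ we also have $\|T-\Pi_LT\|_2\lesssim L^{-a}$ and
$$\|T(v-\Pi_Lv)\|_\infty\lesssim\|v-\Pi_Lv\|_{B^{-a}_{\infty,1}}\lesssim L^{-a}\|v\|_\infty .$$
This is Assumption 3(ii), which is immediate when $a=0$.

Draw the signs independently and uniformly. The integral in (19) is a constant times $J^{-2a-2\beta_*-d}\,\sigma'\Sigma\tilde\sigma$, where $\Sigma_{kl}=\int\chi_k\chi_l/f_Z$ has bounded operator norm. Use $1+x\le e^x$, and then $\mathbb E\exp(\xi'\tilde\sigma)\le\exp(\|\xi\|^2/2)$. The chi-squared divergence of the $n$-sample mixture from $P_0^n$ is then at most
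$$\exp\big(Cn^2J^{-4\beta_*-4a-d}\big)-1 .$$
This is at most one for a suitable $J\asymp n^{2/(4\beta_*+4a+d)}$. The values of $\theta_0$ under $P_0$ and under the mixture differ by a quantity of order $J^{-2\beta_*}\asymp r_n$.

*Step 4: the family for (ii).* Fix one function $\zeta=\delta_{\sigma,\beta}$. Put $e=c_2J^\beta\zeta$, with $c_2>0$ so small that $|e|\le\frac14$. Take
$$h_x(u)=16\big[u+e(x)\{3\zeta(x)u^2-2u^3\}\big],$$
and let $\delta$ be $0$ or $\zeta$.

The derivative $h_x'(u)=16[1+6e(x)u\{\zeta(x)-u\}]$ is at least $8$ on $[-\frac12,\frac12]$ for large $J$. It equals $16$ at both $u=0$ and $u=\zeta(x)$. Under both distributions, therefore, $T=T_0/16$ and $\alpha_0=16$. Assumption 2(ii) holds for every $\gamma$, and Assumption 3(i)–(ii) holds as in Step 3 with $B=0$.

Under $P_\zeta$, the function $\eta_0=16(\zeta+c_2J^\beta\zeta^4)$ is bounded in $C^\beta$ and tends to zero uniformly, so Assumption 2(i) holds. By Jensen's inequality,
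$$\theta_0=16c_0c_2J^\beta\int\zeta^4\gtrsim J^{-3\beta},$$
whereas $\theta_0=0$ under $P_0$. By (19), the chi-squared divergence of the two $n$-sample laws is at most $\exp(CnJ^{-2\beta-2a})-1$. This is at most one for a suitable $J\asymp n^{1/(2\beta+2a)}$, and then $J^{-3\beta}\asymp r_n$.

*Step 5: global identification.* We verify Assumption 3(iii) for both families. Let $\eta\in\mathcal H$ and $\Delta=\|\eta-\eta_0\|_\infty>0$. Elements of $\mathcal H$ have Hölder norm $O(M)$ of order $\beta_1=\min\{\beta,\frac12\}$. Hence $\eta-\eta_0$ has constant sign and absolute value at least $\Delta/2$ on a ball of radius $\varrho\asymp(\Delta/M)^{1/\beta_1}$.

On that ball, $v=G(\eta)-G(\eta_0)$ has constant sign and $|v|\gtrsim\Delta$. Let $\phi\ge0$ be a smooth bump of integral one, rescaled to the ball. Then $|\langle\phi,v\rangle|\gtrsim\Delta$.

On the other hand, $F(\eta)=T_0v$ implies $\|\Delta_Lv\|_\infty\lesssim L^{a+d}Q(\eta)$. For an integer $s>a+d$, the vanishing moments of the wavelets give $\|\Delta_L\phi\|_1\lesssim(L\varrho)^{-s}$. Summing over $L$ yields $\Delta\lesssim\varrho^{-s}Q(\eta)$. Thus
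$$Q(\eta)\gtrsim\Delta\,(\Delta/M)^{s/\beta_1}.$$
Since $\Delta\le2$, this implies $Q(\eta)\ge(\Delta/4)^M$ once $M$ is large enough.

*Step 6: conclusion.* Both families lie in $\mathcal P$ for large $n$. In each family the observations are the same function of $(X,Z,U)$ under all hypotheses. A chi-squared divergence of at most one implies a total variation distance of at most $\frac12$. Under one of the distributions, any estimator therefore errs by at least half the gap in $\theta_0$ with probability at least $\frac14$. ∎

### A.7 Proof of Corollary 1

In both cases, $\beta>a+d/4$ implies $\beta+\gamma>d/2$, so Theorem 1(i) applies. If $\beta<a+d/4$, then in both cases $\max\{\beta,a+\gamma\}<a+d/4$. We may therefore take $\beta_*<a+d/4$ in Theorem 2(i). ∎
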